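# The Scott conjecture for free pro-$p$ groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a free pro-$p$ group of rank $n$. We prove that the subgroup fixed by any pro-$p$ group of automorphisms of $F$ has rank at most $n$ and is strongly inert. This is the pro-$p$ analogue of the theorems of Gersten, Bestvina–Handel and Dicks–Ventura. The bound was previously known for finite groups of automorphisms. We also prove the corresponding theorem for infinite groups of automorphisms of Demushkin groups.

## 1. Introduction

Subgroups of pro-$p$ groups are closed, homomorphisms are continuous, and $d(G)$ is the minimal number of topological generators of $G$. Groups of automorphisms need not be closed. For $\Gamma\le\operatorname{Aut}(G)$, write $\operatorname{Fix}(\Gamma)$ or $G^\Gamma$ for the fixed subgroup, and $\operatorname{Per}(\Gamma)$ for the set of elements with finite $\Gamma$-orbit.

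### Previous results

The fixed subgroup of an automorphism of a discrete free group of rank $n$ is finitely generated, by Gersten [Ge]. Bestvina and Handel [BH] proved Scott's conjecture that it has rank at most $n$. Dicks and Ventura [DV] showed that it is *inert*: its intersection with any subgroup $K$ has rank at most that of $K$.

Now let $F$ be a free pro-$p$ group of rank $n$. The group $\operatorname{Aut}(F)$ is virtually pro-$p$. So the order of an automorphism is a supernatural number $mp^r$, with $m$ finite and prime to $p$, and $0\le r\le\infty$. The following is known.

* Herfort and Ribes [HR] proved that, for $n\ge2$, a nontrivial automorphism of order prime to $p$ has an infinitely generated fixed subgroup. Semmen [Se] extended this to finite $p'$-groups.
* Herfort, Ribes and Zalesskii [HRZ1] conjectured in 1995 that $d(\operatorname{Fix}\alpha)\le n$ when the order of $\alpha$ is a power of $p$. They proved this for $n=2$ and finite order.
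* Scheiderer [Sc] proved that **the fixed subgroup of a finite $p$-group of automorphisms of $F$ is a free factor of $F$**. Herfort, Ribes and Zalesskii [HRZ2] removed the assumption that $F$ has finite rank.

These results leave the case of order $p^\infty$, which corresponds to the theorems of Gersten and Bestvina–Handel. To my knowledge, even finite generation was open in this case.

### New results

Put $\bar d(K)=\max\{d(K)-1,0\}$. A subgroup $H\le G$ is *strongly inert* if
$$\sum_{x\in K\backslash G/H}\bar d(K\cap xHx^{-1})\le \bar d(K)$$
for every finitely generated $K\le G$. This implies $d(H\cap K)\le d(K)$.

**Theorem A.** *Let $p$ be any prime, $F$ a free pro-$p$ group of finite rank $n$, and $\Gamma\le\operatorname{Aut}(F)$.*

1. *$\operatorname{Per}(\Gamma)$ is a closed, strongly inert subgroup of rank at most $n$.*
2. *If $\Gamma$ acts on $F/\Phi(F)$ as a $p$-group, then $\operatorname{Fix}(\Gamma)$ is strongly inert and has rank at most $n$.*

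*In particular, $d(\operatorname{Fix}\alpha)\le n$ for every automorphism $\alpha$ of order $p^r$, $0\le r\le\infty$.*

The hypothesis in (2) says that the closure of $\Gamma$ is a pro-$p$ group. By [HR], it cannot be dropped.

**Theorem B.** *Let $G$ be a Demushkin pro-$p$ group with $d(G)=n\ge3$, and let $\Gamma\le\operatorname{Aut}(G)$ be infinite. Then statements (1) and (2) of Theorem A hold for $G$, with the bound $n-1$ in place of $n$.*

Both bounds are attained. In §8 we determine which automorphisms of $F$ have a finitely generated fixed subgroup, and we bound the ranks of centralizers in (finitely generated free)-by-cyclic pro-$p$ groups.

### Method and credit

The starting point is the method of Jaikin-Zapirain [JZ]. He maps the augmentation ideal into a vector space over a division ring containing a completed group algebra, and obtains group-theoretic conclusions by counting dimensions. We do this with the division rings of fractions $Q(P)$ of $\mathbb F_p[[P]]$, where $P$ runs over torsion-free nilpotent quotients. These are the approximating division rings of [JZ, §3].

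The new observation is that an automorphism acts semilinearly on this vector space, and fixed group elements give fixed vectors. A shortest linear relation between fixed vectors, suitably normalized, has fixed coefficients. The following theorem identifies those coefficients.

**Theorem C.** *Let $P$ be a finitely generated torsion-free nilpotent pro-$p$ group. Let $\Gamma$ be a group of automorphisms of $P$ all of whose finite orbits are single points. Then $Q(P)^\Gamma=Q(P^\Gamma)$.*

The proof of Theorem C extracts derivations from automorphisms close to the identity. This technique comes from work of Ardakov, Wei and Zhang [AWZ] and Ardakov [Ar2] on ideals of Iwasawa algebras. Lemma 2.1 is a form of Ardakov's controller theorem [Ar1]. Our notion of an independent subgroup is a variant of the $L^2$-independence of Antolín and Jaikin-Zapirain [AJ], who showed that it implies inertia; see also Souza [So]. We prove the versions of these statements that we need.

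## 2. Division rings of fractions

Let $k=\mathbb F_p$. This section and Lemma 4.1 also hold for $k=\mathbb Z_p$, which is used only in §7.

Let $P$ be a finitely generated torsion-free nilpotent pro-$p$ group. Roots in $P$ are unique when they exist, and $k[[P]]$ is a left and right Noetherian domain. Let $Q(P)$ be its division ring of fractions. For $K\le P$ we regard $Q(K)$ as a subring of $Q(P)$. Automorphisms of $P$ extend to $Q(P)$.

If $U\le P$ is open and $T$ is a left transversal, then
$$Q(P)=\bigoplus_{t\in T}tQ(U).\tag{1}$$
The same holds for right cosets. Indeed, suppose first that $U$ is normal. The nonzero elements of $k[[U]]$ form an Ore set in $k[[P]]$. The localization $\bigoplus_t tQ(U)$ is a domain of finite dimension over a division ring, so it equals $Q(P)$. The general case follows by applying this to the normal core of $U$, inside both $P$ and $U$.

Let $\pi_{gU}$ be the projection onto the summand $gQ(U)$ in (1). It is right $Q(U)$-linear.

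Let $K\le P$ and $x\in P$. By (1) for $K$,
$$Q(K)x=\bigoplus_s s\,Q(K\cap xUx^{-1})\,x,$$
where $s$ runs over a left transversal of $K\cap xUx^{-1}$ in $K$. The summand indexed by $s$ lies in $sxQ(U)$, and the cosets $sxU$ are distinct. Hence
$$\pi_{gU}(Q(K)x)=0\ \text{ if } g\notin KxU,\qquad \pi_{xU}(Q(K)x)\subseteq Q(K\cap xUx^{-1})\,x.\tag{2}$$
In particular, $Q(K)\cap Q(U)=Q(K\cap U)$.

**Lemma 2.1.** *Let $W_1\ge W_2\ge\cdots$ be open normal subgroups of $P$ with trivial intersection, and let $K\le P$. Then $\bigcap_iQ(KW_i)=Q(K)$.*

*Proof.* Put $U_i=KW_i$ and let $x\in\bigcap_i Q(U_i)$. Choose $0\ne r\in k[[P]]$ with $rx\in k[[P]]$, and an open two-sided ideal $\mathfrak a$ of $k[[P]]$ with $r\notin\mathfrak a$. Set
$$J_i=\{s\in k[[U_i]]: sx\in k[[U_i]]\}.$$
This is a left ideal of a compact Noetherian ring, so it is closed.

Write $r=\sum_t tr_t$ with $r_t\in k[[U_i]]$, using a left transversal of $U_i$. Since $\sum_t t(r_tx)\in k[[P]]$, formula (1) gives $r_t\in J_i$ for all $t$. At least one $r_t$ lies outside $\mathfrak a$.

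Thus the sets $J_i\setminus\mathfrak a$ are nonempty, compact and decreasing. Let $s$ be a common element. Then $s\neq0$, and both $s$ and $sx$ lie in $\bigcap_i k[[U_i]]=k[[K]]$. So $x\in Q(K)$. The other inclusion is clear. ∎

## 3. Proof of Theorem C

We use the following standard facts [DDMS, Chapters 3, 4 and 7].

* A pro-$p$ group of finite subgroup rank, such as a finitely generated nilpotent one, has an open characteristic uniform subgroup.
* Let $A$ be uniform, with minimal generating set $a_1,\dots,a_d$. The sets $A_s=\{g^{p^s}:g\in A\}$ are open characteristic subgroups with trivial intersection. The group $A_s/A_{s+1}$ is central in $A/A_{s+1}$ and is elementary abelian with basis $a_1^{p^s},\dots,a_d^{p^s}$.
* The graded ring of $\mathbb F_p[[A]]$ with respect to its augmentation ideal $\mathfrak m$ is the commutative polynomial ring $\mathbb F_p[Y_1,\dots,Y_d]$. Here $Y_j$ is the class of $y_j=a_j-1$.

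**Lemma 3.1.** *Let $A$ be a nilpotent uniform pro-$p$ group. Let $\beta_1,\beta_2,\dots$ be nontrivial automorphisms of $A$ converging to the identity. There is a proper open subgroup $B<A$ such that every element of $Q(A)$ fixed by all but finitely many $\beta_i$ lies in $Q(B)$.*

*Proof.* Let $s_i$ be the largest integer such that $\beta_i$ acts trivially on $A/A_{s_i}$, and put $q_i=p^{s_i}$. Then $q_i\to\infty$. Since $A_{s_i}/A_{s_i+1}$ is central, $g\mapsto\beta_i(g)g^{-1}$ induces a nonzero homomorphism $A\to A_{s_i}/A_{s_i+1}$. Write it as
$$\beta_i(g)g^{-1}\equiv\prod_{j=1}^d\big(a_j^{q_i}\big)^{\chi_{ij}(g)}\pmod{A_{s_i+1}},\qquad \chi_{ij}\in\operatorname{Hom}(A,\mathbb F_p).$$
The group $\operatorname{Hom}(A,\mathbb F_p)$ is finite. After passing to a subsequence, we may assume that $\chi_{ij}=\chi_j$ is independent of $i$. Then $B=\bigcap_j\ker\chi_j$ is a proper open normal subgroup.

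By (1), the ring $Q(A)$ is graded by $A/B$. Let $\delta_j$ act on $gQ(B)$ as multiplication by $\chi_j(g)$. Each $\delta_j$ is a derivation of $Q(A)$, and
$$\bigcap_j\ker\delta_j=Q(B).$$
Each $\delta_j$ restricts to a continuous map of $R=\mathbb F_p[[A]]$ into itself.

Write $q=q_i$. In $R$ we have $a_j^q=1+y_j^q$ and $A_{s_i+1}\subseteq1+\mathfrak m^{pq}\subseteq1+\mathfrak m^{2q}$. Therefore
$$\beta_i(g)g^{-1}\equiv1+\sum_j\chi_j(g)y_j^q\pmod{\mathfrak m^{2q}}.$$
Multiply on the right by $g$, and extend by linearity and continuity. This gives
$$\beta_i(r)-r\equiv\sum_jy_j^q\,\delta_j(r)\pmod{\mathfrak m^{2q}}\qquad\text{for all } r\in R.\tag{3}$$

Let $x\in Q(A)$ be fixed by almost all $\beta_i$. Choose nonzero $b,c\in R$ such that $a=bx$ and $xc$ lie in $R$. Put
$$z_j=\delta_j(a)c-\delta_j(b)xc=b\,\delta_j(x)\,c\in R.$$
These elements do not depend on $i$. If $\beta_i$ fixes $x$, then $(\beta_i(a)-a)c=(\beta_i(b)-b)xc$. By (3),
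$$\sum_jy_j^qz_j\in\mathfrak m^{2q}\tag{4}$$
for arbitrarily large $q$.

Suppose some $z_j\ne0$. Let $e$ be maximal such that all $z_j$ lie in $\mathfrak m^e$, and let $Z_j$ be the class of $z_j$ in $\mathfrak m^e/\mathfrak m^{e+1}$. Taking $q>e$ in (4) gives
$$\sum_jY_j^qZ_j=0.$$
Every monomial of $Y_j^qZ_j$ has degree at least $q$ in $Y_j$, and degree less than $q$ in each other variable. So different summands share no monomial, and all $Z_j$ vanish. This contradicts the choice of $e$.

Hence $\delta_j(x)=0$ for all $j$, and $x\in Q(B)$. ∎

*Proof of Theorem C.* Choose open characteristic subgroups $W_1\ge W_2\ge\cdots$ of $P$ with trivial intersection. Let $\Gamma_i$ be the kernel of the action of $\Gamma$ on $P/W_i$. It is normal and of finite index in $\Gamma$. Thus
$$E=\bigcup_iQ(P)^{\Gamma_i}$$
is a $\Gamma$-invariant division subring containing $Q(P)^\Gamma$. For $j\ge i$, the group $\Gamma_j$ commutes with each projection $\pi_{gW_i}$. Hence these projections preserve $E$.

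Define
$$K_i=\{g\in P: E\cap gQ(W_i)\ne0\}.$$
Since $E$ is a division ring, $K_i$ is a subgroup. It contains $W_i$ and is $\Gamma$-invariant. Since the projections preserve $E$, we have $E\subseteq Q(K_i)$.

Let $j\ge i$. Then $K_j\le K_i$. Conversely, a nonzero element of $E\cap gQ(W_i)$ has a nonzero component in $g'Q(W_j)$ for some $g'\in gW_i$. So $K_i=K_jW_i$. Put $K=\bigcap_jK_j$. By compactness $K_i=KW_i$, and Lemma 2.1 gives
$$E\subseteq Q(K).$$
It remains to show that $\Gamma$ fixes $K$ pointwise.

Let $A$ be an open characteristic uniform subgroup of $K$. Suppose that each $\Gamma_i$ contains an element $\beta_i$ acting nontrivially on $A$. The restrictions $\beta_i|_A$ converge to the identity, and each element of $E$ is fixed by almost all $\beta_i$. By Lemma 3.1, there is a proper open subgroup $B<A$ with
$$E\cap Q(A)\subseteq Q(B).$$

Pick $g\in A\setminus B$, and pick $i$ with $K\cap W_i\le B$. As $g\in K_i$, there is a nonzero $x\in E\cap gQ(W_i)$. Then
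$$g^{-1}x\in Q(K)\cap Q(W_i)=Q(K\cap W_i)\subseteq Q(B).$$
So $x\in gQ(B)\subseteq Q(A)$, and hence also $x\in Q(B)$. This contradicts (1).

Therefore some $\Gamma_i$ acts trivially on $A$. All $\Gamma$-orbits in $A$ are then finite, so $\Gamma$ fixes $A$ by hypothesis. By uniqueness of roots, $\Gamma$ fixes $K$. Thus $Q(P)^\Gamma\subseteq Q(K)\subseteq Q(P^\Gamma)$. The reverse inclusion is clear. ∎

## 4. From group elements to vectors

In §§4–6, $G$ is either a free pro-$p$ group of finite rank or a Demushkin group with $d(G)\ge3$.

In the second case $G$ is a Poincaré duality group of dimension 2. Its subgroups of infinite index are free pro-$p$. Each open subgroup $O$ is Demushkin, with
$$d(O)=2+|G:O|\,(d(G)-2).\tag{5}$$
See [Ser, I.4.5].

Let $N_c/\gamma_c(G)$ be the finite torsion subgroup of $G/\gamma_c(G)$, and put $P_c=G/N_c$. The $N_c$ form a descending chain of characteristic subgroups, and
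$$\bigcap_cN_c=1.\tag{6}$$
For free $G$ this is classical, since $N_c=\gamma_c(G)$. For Demushkin $G$ we prove (6) in §7 from Lemma 4.1, whose proof does not use (6).

When $c$ is fixed, a bar denotes the image in $P_c$ or $k[[P_c]]$. Let $I_G$ be the augmentation ideal of $k[[G]]$. Define
$$V_c=Q(P_c)\otimes_{k[[G]]}I_G,\qquad \partial g=1\otimes(g-1)\quad(g\in G).$$
This is a left vector space over $Q(P_c)$, and $\partial(gh)=\partial g+\bar g\,\partial h$.

If $u_1,\dots,u_r$ generate a subgroup $K$, then the elements $u_l-1$ generate $I_K$ as a left ideal. Hence
$$\partial K\subseteq\sum_lQ(\bar K)\,\partial u_l.\tag{7}$$

An automorphism $\beta$ of $G$ acts on both tensor factors, and so acts additively on $V_c$. It satisfies
$$\beta(a\,\partial g)=\beta(a)\,\partial(\beta g)\qquad(a\in Q(P_c)).\tag{8}$$

**Lemma 4.1.** *Let $O\ge N_c$ be an open subgroup with minimal generating set $g_1,\dots,g_d$.*

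1. *If $G$ is free, then $\partial g_1,\dots,\partial g_d$ are linearly independent over $Q(\bar O)$.*
2. *If $G$ is Demushkin, the $Q(\bar O)$-linear relations among these vectors are the left multiples of one row $(\bar r_1,\dots,\bar r_d)$, with $r_i\in k[[O]]$. The reductions of the $r_i$ modulo $p$ generate the augmentation ideal of $\mathbb F_p[[O]]$ as a right ideal.*

*Proof.* By (1), $Q(P_c)=Q(\bar O)\otimes_{k[[O]]}k[[G]]$. So $V_c=Q(\bar O)\otimes_{k[[O]]}I_G$. For a right transversal $T\ni1$ of $O$ in $G$,
$$I_G=I_O\oplus\bigoplus_{1\ne t\in T}k[[O]](t-1).$$
Hence $Q(\bar O)\otimes_{k[[O]]}I_O$ embeds in $V_c$, and we may compute the relations there.

If $G$ is free, then $O$ is free on the $g_i$, and $I_O$ is a free module on the $g_i-1$. This proves (1).

If $G$ is Demushkin, the minimal free resolution of $I_O$ is
$$0\to k[[O]]\to k[[O]]^d\to I_O\to0.$$
The standard basis maps to the $g_i-1$, and the first map sends $1$ to a row $(r_1,\dots,r_d)$. Tensoring with $Q(\bar O)$ gives the description of the relations. The resolution over $\mathbb Z_p$ reduces to the one over $\mathbb F_p$. By Poincaré duality,
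$$\mathbb F_p[[O]]\Big/\sum_ir_i\,\mathbb F_p[[O]]=H^2(O,\mathbb F_p[[O]])\cong\mathbb F_p.$$
Since $\mathbb F_p[[O]]$ is local, this proves the last assertion. ∎

Taking $O=G$ and $c\ge2$, we obtain
$$\dim_{Q(P_c)}V_c=\begin{cases}d(G)&\text{if $G$ is free,}\\ d(G)-1&\text{if $G$ is Demushkin.}\end{cases}\tag{9}$$

**Lemma 4.2.** *Let $L\le G$, of infinite index if $G$ is Demushkin. Let $g_1,\dots,g_m\in L$ be linearly independent modulo $\Phi(L)$. There is an open subgroup $O\ge L$ such that, for all large $c$, the vectors $\partial g_1,\dots,\partial g_m\in V_c$ are linearly independent over $Q(\bar O)$.*

*Proof.* Every homomorphism $L\to\mathbb F_p$ extends to some open subgroup containing $L$. So there is an open $O\ge L$ in which the $g_i$ are independent modulo $\Phi(O)$. This persists if we shrink $O$ towards $L$. In the Demushkin case, (5) lets us assume $d(O)>m$.

Extend the $g_i$ to a minimal generating set $g_1,\dots,g_d$ of $O$. By (6) and compactness, $N_c\le\Phi(O)$ for large $c$. The free case now follows from Lemma 4.1.

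In the Demushkin case, $r_1,\dots,r_d$ span the $d$-dimensional space $I_O/I_O^2$. In particular $r_d\notin I_O^2$. The kernel of $\mathbb F_p[[O]]\to\mathbb F_p[[\bar O]]$ lies in $I_O^2$, because $N_c\le\Phi(O)$. Hence $\bar r_d\ne0$. So every nontrivial relation involves $\partial g_d$, and $d>m$. ∎

Lemma 4.2 gives independence over a division subring. To bound ranks we need independence over all of $Q(P_c)$.

**Definition.** A subgroup $H\le G$ is *independent* if the following holds. Whenever $h_1,\dots,h_m\in H$ are linearly independent modulo $\Phi(H)$, the vectors $\partial h_1,\dots,\partial h_m$ are linearly independent over $Q(P_c)$ for all large $c$.

By (9), an independent subgroup $H$ satisfies $d(H)\le d(G)$ in the free case. In the Demushkin case it satisfies $d(H)\le d(G)-1$, so it has infinite index by (5). In both cases $H$ is free pro-$p$ of finite rank.

## 5. Fixed subgroups are independent

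Let $\operatorname{Aut}^1(G)$ be the group of automorphisms acting trivially on the finite group $G/[G,G]G^{p^2}$.

**Lemma 5.1.** *Let $\beta\in\operatorname{Aut}^1(G)$. An element of $P_c$ or of $G$ that is fixed by a positive power of $\beta$ is fixed by $\beta$.*

*Proof.* The group $M_i=N_i/N_{i+1}$ is torsion-free, and the image $M_i'$ of $\gamma_i(G)$ has finite index in it. Since $M_i'$ is central in $P_{i+1}$, so is $M_i$, by uniqueness of roots.

The lattice $M_i'$ is an equivariant quotient of $(G^{\mathrm{ab}})^{\otimes i}$, so $\beta\equiv1\pmod{p^2}$ on $M_i'$. The periodic vectors of $M'_i$ form a saturated $\mathbb Z_p$-submodule. On this submodule $\beta$ has finite order and is congruent to $1$ modulo $p^2$. The principal congruence subgroup of level $p^2$ in $\mathrm{GL}_r(\mathbb Z_p)$ is torsion-free, so these vectors are fixed. It follows that all periodic elements of $M_i$ are fixed.

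Let $g\in P_c$ satisfy $\beta^r(g)=g$ with $r\ge1$, and suppose that $z=g^{-1}\beta(g)\ne1$. Choose $i<c$ maximal with $z\in N_i/N_c$. The image of $z$ in $M_i$ is nontrivial and periodic, hence fixed. In $P_{i+1}$ we therefore have $g=\beta^r(g)=gz^r$. This is impossible, since $M_i$ is torsion-free.

The statement for $G$ follows from (6). ∎

**Proposition 5.2.** *Let $\Delta\le\operatorname{Aut}^1(G)$, with $\Delta\ne1$ if $G$ is Demushkin. Then $H=\operatorname{Fix}(\Delta)$ is independent.*

*Proof.* By (6), roots in $G$ are unique. So an automorphism fixing an open subgroup pointwise is trivial. Thus $H$ has infinite index in the Demushkin case.

Let $h_1,\dots,h_m\in H$ be independent modulo $\Phi(H)$, and let $O\ge H$ be given by Lemma 4.2. Let $H_c$ be the preimage of $P_c^\Delta$ in $G$. The subgroups $H_c$ decrease, and their intersection is $H$ by (6). By compactness, $H_c\le O$ for large $c$. Lemma 5.1 shows that Theorem C applies to the action of $\Delta$ on $P_c$. Hence, for large $c$,
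$$Q(P_c)^\Delta=Q(P_c^\Delta)\subseteq Q(\bar O).$$

Fix such a $c$, large enough also for Lemma 4.2. Suppose that $\sum_ia_i\,\partial h_i=0$ is a nontrivial relation over $Q(P_c)$. Choose one with as few nonzero coefficients as possible, and scale it so that one coefficient is $1$.

For $\beta\in\Delta$, formula (8) gives
$$\sum_i(\beta(a_i)-a_i)\,\partial h_i=0.$$
This relation has fewer nonzero coefficients, so it is trivial. Thus every $a_i$ lies in $Q(P_c)^\Delta\subseteq Q(\bar O)$. This contradicts Lemma 4.2. ∎

**Corollary 5.3.** *Let $\Gamma\le\operatorname{Aut}(G)$, infinite if $G$ is Demushkin. Then $\operatorname{Per}(\Gamma)$ is a closed independent subgroup. If $\Gamma$ acts on $G/\Phi(G)$ as a $p$-group, then $\operatorname{Fix}(\Gamma)$ is independent.*

*Proof.* The group $\Delta=\Gamma\cap\operatorname{Aut}^1(G)$ is normal and of finite index in $\Gamma$. It is nontrivial if $\Gamma$ is infinite. By Lemma 5.1, $\operatorname{Per}(\Gamma)=\operatorname{Fix}(\Delta)$. Call this subgroup $H_0$. By Proposition 5.2 it is independent, and hence free pro-$p$ of finite rank.

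Suppose that $\Gamma$ acts on $G/\Phi(G)$ as a $p$-group. The automorphisms of a finite $p$-group that are trivial on its Frattini quotient form a $p$-group. Hence $\Gamma/\Delta$ is a finite $p$-group. It acts on $H_0$ with fixed subgroup $H=\operatorname{Fix}(\Gamma)$.

By Scheiderer's theorem, stated in §1, $H$ is a free factor of $H_0$. So $H/\Phi(H)\to H_0/\Phi(H_0)$ is injective, and $H$ is independent. ∎

This proves the rank bounds in Theorems A and B.

## 6. Inertia

The next proposition completes the proofs of Theorems A and B, apart from (6) for Demushkin groups.

**Proposition 6.1.** *Every independent subgroup $H\le G$ is strongly inert.*

*Proof.* Let $h_1,\dots,h_m$ be a minimal generating set of $H$, and let $K\le G$ be finitely generated. Let $x_1,\dots,x_r$, with $r\ge1$, represent distinct double cosets in $K\backslash G/H$ for which
$$L_j=K\cap x_jHx_j^{-1}\ne1.$$
Choose $g_{j0},\dots,g_{jm_j}\in L_j$ independent modulo $\Phi(L_j)$. It suffices to prove that $\sum_jm_j\le d(K)-1$ for all such choices.

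Let $O_j\ge L_j$ be given by Lemma 4.2. By compactness there is an open $U\ge H$ such that the double cosets $Kx_jU$ are distinct and $K\cap x_jUx_j^{-1}\le O_j$ for all $j$. Take $c$ so large that:

* $N_c\le U$, and every $\bar g_{ji}$ is nontrivial;
* the $\partial h_l$ are independent over $Q(P_c)$;
* for each $j$, the vectors $\partial g_{j0},\dots,\partial g_{jm_j}$ are independent over $Q(\bar O_j)$.

For $\bar g\ne1$, put $e(g)=(\bar g-1)^{-1}\partial g$. Define
$$z_{ji}=e(g_{ji})-e(g_{j0})\qquad(1\le i\le m_j).$$

The linear map $\varepsilon:V_c\to Q(P_c)$, $a\otimes u\mapsto a\bar u$, sends each $e(g)$ to $1$. By (7), the $Q(\bar K)$-span $S$ of $\partial K$ has dimension at most $d(K)$ over $Q(\bar K)$. The $z_{ji}$ lie in its proper subspace $S\cap\ker\varepsilon$. So it is enough to show that the $z_{ji}$ are independent over $Q(\bar K)$.

The identity
$$\partial(xhx^{-1})=\bar x\,\partial h-(\bar x\bar h\bar x^{-1}-1)\,\partial x$$
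gives $e(xhx^{-1})=\bar x\,e(h)-\partial x$. The terms $\partial x_j$ cancel in $z_{ji}$. So by (7),
$$z_{ji}=\bar x_j\sum_lb_{jil}\,\partial h_l,\qquad b_{jil}\in Q(\bar H)\subseteq Q(\bar U).$$

Suppose that $\sum_{j,i}a_{ji}z_{ji}=0$ is a nontrivial relation over $Q(\bar K)$. After renumbering and scaling, $a_{11}=1$. Independence of the $\partial h_l$ gives
$$\sum_{j,i}a_{ji}\,\bar x_j\,b_{jil}=0\qquad\text{for every } l.$$

Apply the right $Q(\bar U)$-linear projection $\pi=\pi_{\bar x_1\bar U}$. By (2), $\pi(a_{ji}\bar x_j)=0$ for $j\ne1$. Also by (2), $\pi(a_{1i}\bar x_1)=a_i'\bar x_1$, where
$$a_i'\in Q(\bar K\cap\bar x_1\bar U\bar x_1^{-1})\subseteq Q(\bar O_1),\qquad a_1'=1.$$
Thus $\sum_ia_i'\bar x_1b_{1il}=0$ for all $l$, which means that $\sum_ia_i'z_{1i}=0$.

This is a relation over $Q(\bar O_1)$ among $\partial g_{10},\dots,\partial g_{1m_1}$. The coefficient of $\partial g_{11}$ is $(\bar g_{11}-1)^{-1}\ne0$, contradicting the choice of $c$. ∎

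## 7. Demushkin groups are residually torsion-free nilpotent

This section is needed only for Theorem B. Many Demushkin groups are known to be residually free pro-$p$ [SZ], and (6) follows for those. The following argument covers all cases.

**Proposition 7.1.** *If $G$ is Demushkin and $d(G)\ge3$, then $M=\bigcap_cN_c$ is trivial.*

*Proof.* We use $k=\mathbb Z_p$. Suppose there is $g\in M\setminus\Phi(M)$. Choose an open $O\ge M$ with $g\notin\Phi(O)$, and then $c\ge2$ with $N_c\le O$. Extend $g=g_1$ to a minimal generating set $g_1,\dots,g_d$ of $O$.

We claim that $\partial g\ne0$ in $V_c$. Otherwise Lemma 4.1 gives $\bar r_2=\dots=\bar r_d=0$. The augmentation ideal of $\mathbb F_p[[\bar O]]$ is then a principal right ideal, so $\bar O$ is procyclic. But $G$ has one relator and at least three generators, so $P_c$ maps onto $\mathbb Z_p^2$. Its open subgroup $\bar O$ cannot be procyclic. This proves the claim.

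Choose a left linear functional $f:V_c\to Q(P_c)$ with $f(\partial g)\ne0$. After multiplying $f$ on the right by a common denominator, we may assume that $f(1\otimes I_G)\subseteq\mathbb Z_p[[P_c]]$. The resulting module homomorphism $I_G\to\mathbb Z_p[[P_c]]$ is continuous, since $I_G$ is finitely generated. Put $\lambda=f(\partial g)$.

By the Malcev correspondence and Ado's theorem, $P_c$ has a faithful continuous unitriangular representation over $\mathbb Q_p$. By the $p$-adic Stone–Weierstrass theorem, polynomials in its matrix entries are dense in $C(P_c,\mathbb Q_p)$. So the nonzero measure $\lambda$ is nonzero on some monomial in these entries. Such a monomial is a matrix entry of a tensor power $\rho$ of the representation. Thus $\rho$ is unitriangular and $\rho(\lambda)\ne0$.

Now
$$x\longmapsto\begin{pmatrix}\rho(\bar x)&\rho(f(\partial x))\\0&1\end{pmatrix}$$
is a continuous unitriangular representation of $G$ over $\mathbb Q_p$. Its image is torsion-free nilpotent, so it kills $M$. It does not kill $g$, a contradiction. Hence $M=\Phi(M)$, and $M=1$. ∎

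## 8. Consequences and sharpness

Let $F$ be free pro-$p$ of rank $n$. Every $\alpha\in\operatorname{Aut}(F)$ factors as $\alpha_p\alpha_{p'}$ in the procyclic group it generates. Here $\alpha_p$ generates a pro-$p$ group, and $\alpha_{p'}$ has finite order prime to $p$.

**Corollary 8.1.** *The group $\operatorname{Fix}(\alpha)$ is infinitely generated if and only if $\operatorname{Fix}(\alpha_p)$ is nonabelian and $\alpha_{p'}$ acts nontrivially on it. In all other cases $d(\operatorname{Fix}\alpha)\le n$.*

*Proof.* By Theorem A, $H=\operatorname{Fix}(\alpha_p)$ is free of rank at most $n$. The group $\operatorname{Fix}(\alpha)$ is the fixed subgroup of $\alpha_{p'}$ on $H$. If $H$ is procyclic or this action is trivial, the bound is clear. Otherwise apply the theorem of Herfort and Ribes stated in §1. ∎

**Corollary 8.2.** *Let $E$ be a pro-$p$ group containing $F$ as a normal subgroup, and let $S\subseteq E$. Then $d(C_F(S))\le n$. If $E/F$ is procyclic, then $d(C_E(S))\le n+1$.*

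*Proof.* Apply Theorem A(2) to the conjugation action of $\langle S\rangle$. The quotient $C_E(S)/C_F(S)$ embeds in $E/F$. ∎

**Corollary 8.3.** *The periodic points of any endomorphism $\varphi$ of $F$ form a closed subgroup of rank at most $n$.*

*Proof.* In the profinite monoid $\operatorname{End}(F)$, the powers $\varphi^{j!}$ converge to an idempotent $\eta$. The group $\eta(F)$ is free of rank at most $n$ and contains all periodic points. The map $\varphi$ restricts to an automorphism of $\eta(F)$. Apply Theorem A(1). ∎

**Sharpness.** Let $x_1,\dots,x_n$ be a basis of $F$, with $n\ge2$. The automorphism that sends $x_n$ to $x_nx_1$ and fixes the other $x_i$ has order $p^\infty$. Its fixed subgroup contains $x_1,\dots,x_{n-1}$, which are independent modulo $\Phi(F)$. It is not generated by them, since it also contains $x_nx_1x_n^{-1}$. So its rank is exactly $n$.

For Theorem B, take the pro-$p$ surface group
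$$G=\Big\langle a_1,b_1,\dots,a_g,b_g\ \Big|\ \prod_i a_ib_ia_i^{-1}b_i^{-1}\Big\rangle,\qquad g\ge2.$$
The Dehn twist $b_1\mapsto b_1a_1$ has order $p^\infty$ and fixes the other $2g-1$ generators. So its fixed subgroup has rank exactly $d(G)-1$.
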